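# Smooth orbifold limits in the space of Ricci flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that noncollapsed Ricci flows with bounded scalar curvature and bounded $L^{m/2}$ curvature subconverge to a smooth Ricci flow on one fixed smooth orbifold. This improves the $C^0$-orbifold compactness theorem of Chen and Wang. We also show, in every dimension, that if a closed Ricci flow with bounded $L^{m/2}$ curvature becomes singular at time $T$, then $\limsup_{t\to T}(T-t)\max R>0$.

## 1 Introduction

In their study of the Kähler Ricci flow on Fano surfaces, Chen and Wang [CW] introduced the space $\mathscr M=\mathscr M(m,c,\sigma,\kappa,E)$. It consists of the families $g(t)$, $-1\le t\le1$, on closed $m$-manifolds $X$ such that

- $\partial_tg=-Ric+c_0g$ for a constant $0\le c_0\le c$;
- $|R|\le\sigma$;
- $\mathrm{Vol}\,B(x,r)\ge\kappa r^m$ for all $x$, all $t$ and all $r\le1$;
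- the energy $\int_X|Rm|^{m/2}$ is at most $E$ at every time.

Their main theorem says that the slices at $t=0$ of a sequence in $\mathscr M$ subconverge to a $C^0$-orbifold. It gives only continuity of the metric at the singular points, and it does not compare the limits at different times. Both limitations have the same cause: a Ricci-flat bubble might shrink to a point, or grow out of one, in finite time. We prove that this cannot happen.

**Theorem 1.** *Let $(X_i,x_i,g_i(t))$ be a pointed sequence in $\mathscr M$. After passing to a subsequence, there are a $C^\infty$-orbifold $\hat X$ with finitely many singular points and a complete smooth orbifold solution $\hat g(t)$, $-1<t<1$, of the limiting equation, such that*
$$(X_i,x_i,g_i(t))\to(\hat X,\hat x,\hat g(t))$$
*in the Cheeger–Gromov sense for every $t\in(-1,1)$. The convergence is smooth in spacetime on the regular part. Near each singular point the curvature of $g_i(t)$ blows up at every time.*

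In particular, a curvature bound at one time in a compact interval $I\subset(-1,1)$ implies a uniform curvature bound on $X\times I$, both forward and backward in time. The same analysis applies at a singular time.

**Theorem 2.** *Let $g(t)$, $0\le t<T<\infty$, be a Ricci flow on a closed $m$-manifold with $\sup_t\int|Rm|^{m/2}<\infty$. If the flow does not extend smoothly past $T$, then*
$$\limsup_{t\to T}\,(T-t)\max R(\cdot,t)>0 .$$
*In particular, a flow with bounded energy and bounded scalar curvature extends.*

The shrinking sphere shows that this rate is optimal. In high dimensions the energy bound cannot be dropped, by the example in [O1].

For Einstein metrics, smooth orbifold compactness goes back to [An], [BKN] and [Ti], and bubble trees to [Ba] and [AC]. For flows with bounded scalar curvature in dimension four, Bamler–Zhang [BZ] and Simon [Si] showed that the energy is automatically bounded and that the limit at a singular time is a $C^0$-orbifold; see also [LS]. Without an energy bound, Bamler [Bam] obtained limits that are smooth off a set of codimension four. Scalar curvature blowup at Type I singularities is proved in [EMT] and [BD].

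The closest work is the recent pair of preprints [O2], [O3]. They prove that a closed four-dimensional flow with bounded scalar curvature extends. Theorem 2 extends this to all dimensions under the energy bound, and gives the sharp rate. To our knowledge Theorem 1 is new also when $m=4$.

We take our general strategy from [O2] and [O3]. One attaches an ALE end to a concentrating region and considers the renormalized Einstein–Hilbert functional, as in Deruelle–Ozuch [DO]. It increases at a rate given by $\int|Ric|^2$. An inequality of Łojasiewicz type says that it is much smaller than its gradient, and together these facts freeze the region. The inequality is proved by a finite dimensional reduction on a bubble tree, in the tradition of Biquard [Bi] and Ozuch [Oz].

There are four new ingredients.

1. The inequality of [O3] uses a supremum norm that weighs all bubbles equally. When $m>4$ the flow does not control this norm on small bubbles. We prove an inequality in $L^2$, which is what the flow controls.
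2. We obtain the expansion of the reduced functional in the neck lengths from a short monodromy argument, which works in all dimensions.
3. We remove the influence of the ambient flow by an explicit correction and absorb the remaining error by hole filling.
4. We prove persistence of necks uniformly and in both time directions, as a compactness theorem requires.

**Remark.** We use one result of [O3] as a black box: its path selection theorem, restated as Theorem 2.3 below. It is a statement about holomorphic functions and involves no geometry. It is available so far only as a preprint, and both of our theorems depend on it.

Section 2 collects notation and quoted results. Section 3 proves that necks in refined sequences persist. Section 4 deduces the theorems. Two analytic lemmas are proved in the appendices.

## 2 Preliminaries

### 2.1 Setup of Notations

We assume $m\ge4$, since there are no nonflat bubbles in lower dimensions. After a bounded time dependent rescaling, all flows solve $\partial_tg=-2Ric$.

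The letter $\Gamma$ denotes a nontrivial finite subgroup of $O(m)$ acting freely on the sphere. It fixes no nonzero vector. Put $r=|x|$ and $A(a,b)=\{a\le r\le b\}\subset\mathbb R^m$, and let $g_E$ be the Euclidean metric. Tensors on $A(a,b)/\Gamma$ are regarded as invariant tensors on $A(a,b)$, and all charts are equivariant.

We write $|T|_j$ for the scale invariant $C^{j,1/2}$ norm of the components of $T$ at radius $r$. Fix $k=8$ and a noninteger $\beta\in(\frac{m-2}2,m-2)$.

**Definition 2.1.** An *$\epsilon$-neck with radii $(a,b)$*, where $b\ge4a$, is an embedding $\Psi:A(a,b)/\Gamma\to X$ with $|\Psi^*g-g_E|_k\le\epsilon$.

Two elementary facts are used often.

**(G)** Two charts on overlapping annuli in which a metric is $\mu$-close to $g_E$ differ by $O(\mu)$ from an orthogonal map. A chain of such charts can therefore be rotated one after another and glued by cutoffs, and the errors do not accumulate.

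**(L)** In weighted Hölder spaces on $\mathbb R^m$, the Laplacian is an isomorphism from tensors of size $(1+r)^{-\alpha}$ to tensors of size $(1+r)^{-\alpha-2}$ if $0<\alpha<m-2$. Invariant vector fields have mean zero on spheres, so for them the range is $0<\alpha<m-1$. For every noninteger $\alpha$ there is a bounded right inverse. All of this survives small scale invariant perturbations of the operator.

### 2.2 Ricci Flow

Let $r_{Rm}(x,t)$ be the largest $r\le1$ with $|Rm|\le r^{-2}$ on $B_t(x,r)$. Following [CW], we call a sequence of closed Ricci flows on an open interval *refined* if, on each compact subinterval,

- $\sigma_i=\sup|R|\to0$,
- the energy is at most $E$, and
- the flows are $\kappa$-noncollapsed on scales tending to infinity.

Blowing up flows in $\mathscr M$, or a refined sequence, gives a refined sequence.

**Theorem 2.2** ([CW, §§3.3, 3.4, 4.1]). *Consider a sequence in $\mathscr M$ or a refined sequence, at times in a compact part of the open time interval.*

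*(a) Pointed slices subconverge to a $C^0$-orbifold with finitely many singular points. For a refined sequence the limit is a Ricci-flat ALE orbifold. The singular points are exactly the limits of points with $r_{Rm}\to0$, and their groups are nontrivial.*

*(b) Volume ratios at scales at most $1$ are bounded above. If $|Rm|(x)$ is large, then $B(x,|Rm|^{-1/2}(x))$ contains a definite amount of energy.*

*(c) If $r=r_{Rm}(x,t)$, then $|Rm|\le Cr^{-2}$ on a backward parabolic ball of size $r/C$ about $(x,t)$.*

Perelman's pseudolocality theorem [Pe] gives (c) forward in time too. On the resulting two-sided parabolic ball,
$$|\nabla^jRm|\le C_jr^{-2-j},\qquad|\nabla^jRic|\le C_j\sqrt\sigma\,r^{-1-j}.\tag{2.1}$$
The first bound is Shi's. For the second ([BZ, Lemma 6.1]), integrate $\partial_tR=\Delta R+2|Ric|^2$ against a cutoff and apply interior estimates to the linear equation $\partial_tRic=\Delta_LRic$.

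By analyticity, a Ricci-flat limit that is flat on an open set is $\mathbb R^m$ or a cone $\mathbb R^m/\Gamma$. By volume comparison, the singular groups of a nonflat Ricci-flat limit have smaller order than its group at infinity.

### 2.3 The Renormalized Functional

Suppose that $g$ has one end, on which $|g-g_E|_2=O(r^{-\beta})$. Put
$$\mathcal E(g)=\lim_{D\to\infty}\Big(\int_{r<D}R\,d\mu-\int_{r=D}(\partial_jg_{ij}-\partial_ig_{jj})\frac{x^i}{r}\,dS\Big).$$
The limit exists, because the scalar curvature density is a linear divergence plus an integrable quadratic term. As for the ADM mass, it does not depend on the chart [Bar]; see also [DO]. It has degree $m-2$ in length. For variations $u$ with the same decay,
$$D\mathcal E_g(u)=-\int\langle Ric-\tfrac12Rg,u\rangle\,d\mu.\tag{2.2}$$

### 2.4 Path Selection

Let $Q(A,c)=\{L\in\mathbb C:\operatorname{Re}L>A,\ |\operatorname{Im}L|<c(\operatorname{Re}L)^2\}$. Consider a holomorphic function $P(L_1,\dots,L_n,z)$, real at real points, where $z$ ranges near $0\in\mathbb C^d$. It is *admissible* if it, and all coefficients obtained recursively from (ii), have the following properties.

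(i) It is bounded on a product of regions $Q$, locally uniformly in $z$.

(ii) In each $L_e$ it has an expansion $\sum_pe^{-pL_e}\sum_{j\le j_p}L_e^jP_{pj}$. Here $p$ runs over a locally finite subset of $[0,\infty)$, and $j_0=0$. The remainder after the terms $p\le B$ is $O(e^{-(B+\epsilon_B)\operatorname{Re}L_e})$ for some $\epsilon_B>0$, uniformly on smaller regions.

(iii) The coefficients of all orders are holomorphic on one common product of half-strips and one common neighborhood of $z=0$.

(iv) If some lengths satisfy $\operatorname{Re}L_e=c_eU+o(U)$ with $c_e>0$, the iterated expansion can be grouped by total exponent, with remainders of strictly better exponential order in $U$. It suffices to obtain this by successive expansions in single lengths.

**Theorem 2.3** ([O3, §3.1]). *Suppose that finitely many sign conditions on admissible functions hold along a real sequence with all $L_e\to\infty$ and $z\to0$. Then they hold on the tail of a real analytic path with the same limits, along which every coordinate is eventually monotone or constant. Finite limits of admissible functions along the sequence can be imposed on the path as well.*

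Let $\mathcal D_eF=F(\dots,L_e+2\pi i,\dots)-F$. We say that $F$ has **property (D)** if it is bounded and holomorphic on $Q^n\times\{|z|<r_0\}$, is real at real points, and for some $c>0$ satisfies
$$|\mathcal D_e^NF|\le C_Ne^{-cN\operatorname{Re}L_e}\qquad\text{for all }e\text{ and }N,$$
wherever the left side is defined. Lemma B.1 shows that such a function is admissible. The next statement is a variant of a corollary in [O3, §3.1].

**Corollary 2.4.** *Let $F$ have property (D). Along any real sequence with $L_e\to\infty$, $z\to0$ and $0\ne F\to0$,*
$$|F|=o\Big(|\partial_zF|+\sum_ee^{L_e}|\partial_{L_e}F|\Big).$$

*Proof.* Otherwise $F\neq0$, $|\partial_zF|^2\le CF^2$ and $|\partial_{L_e}F|^2\le Ce^{-2L_e}F^2$ along a subsequence. Property (D) passes to sums, products and, on a smaller domain, derivatives. So these conditions hold on a monotone path with $F\to0$. On it, $|d\log|F||\le C(|dz|+\sum e^{-L_e}|dL_e|)$. The right side has finite integral, a contradiction. ∎

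## 3 Refined Sequences

In this section the flows form a refined sequence, times lie in a compact subinterval, and $i$ is large. We often omit $i$. The constant $\epsilon_1>0$ is small and depends only on $m,\kappa,E$.

### 3.1 Neck Structure

**Lemma 3.1 (Core of a Neck).** *On an $\epsilon_1$-neck with radii $(a,b)$, $b\le1$, we have $r/C\le r_{Rm}\le Cr$. The inner boundary encloses a region of diameter at most $Ca$, which we call the core.*

*Proof.* Take $\epsilon$-necks with $\epsilon\to0$ and rescale any subannulus $A(s,4s)$ to unit size. The limit contains a flat annulus modulo $\Gamma$, so it is flat. The lift of this annulus to $\mathbb R^m$ is an equivariant rigid motion. Hence the limit is $\mathbb R^m/\Gamma$ and the annulus is centered at the vertex. Both assertions now follow from Theorem 2.2(a) by contradiction. ∎

We write $X_\rho$ for the union of the core and $\{r\le\rho\}$. Its volume is at most $C\rho^m$. The next lemma is a version of the neck estimates of [Ba] and [AC]. It does not use the flow.

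**Lemma 3.2 (Decay along a Neck).** *Let $K\le\epsilon\le\epsilon_1$ and $\mu=\epsilon(a/r)^{1/2}+K(r/b)^{1/2}$. Suppose that an $\epsilon$-neck with radii $(a,b)$ satisfies $r^2|Ric|_{k-2}\lesssim\mu$, and that $r^2|Rm|\lesssim K$ on $A(b/4,b)$.*

*Then $r^2|Rm|\le C\mu$. On $A(2a,b/2)$ there is a harmonic chart with $|g-g_E|_k\le C\mu$, whose radial function is $(1+O(\epsilon))r$. The cases $a=0$ and $b=\infty$ are allowed, with the corresponding term of $\mu$ omitted.*

*Proof.* Let $0<a<b<\infty$; the other cases follow by taking limits. Suppose that $M=\sup r^2|Rm|/\mu\to\infty$ along a sequence with $\epsilon\to0$. The supremum is attained at a radius $r_0<b/4$ with $r_0/a\to\infty$. Rescale so that $r_0=1$, and divide $Rm$ by $M\mu(r_0)$.

By the equation $\Delta Rm=Rm*Rm+\nabla^2Ric$ and the Bianchi identity, we obtain a nonzero harmonic, divergence free limit $Z$ with $|Z|\le r^{-2}\max(r^{1/2},r^{-1/2})$. If its domain is a punctured ball, then $Z$ vanishes near the boundary and hence everywhere. If its domain is $\mathbb R^m\setminus\{0\}$, the growth bound forces $m=4$ and $Z=r^{-2}Z_0$ with $Z_0$ constant. Then $\operatorname{div}Z=0$ gives $Z_0=0$. This contradiction bounds $M$.

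Each dyadic annulus now has a chart with $|g-g_E|_k\le C\mu$. Glue these by (G). Correct the coordinate functions by $O(r\mu)$ to make them harmonic, using right inverses of $\Delta$ with weights $r^{1/2}$ and $r^{3/2}$. The assertion about the radial function also follows from (G). ∎

**Lemma 3.3 (The Bubble inside a Neck).** *Let $b_i\le1$, and suppose that $(X_i,y_i,b_i^{-2}g_i)$ converges to $\mathbb R^m/\Gamma$ with $y_i$ tending to the vertex. Fix a small $\epsilon$. Let $a_i$ be the infimum of the inner radii of $\epsilon$-necks that have outer radius $b_i$ and meet $B(y_i,b_i)$.*

*Then $0<a_i=o(b_i)$. Every limit at scale $a_i$, based in the core of such a neck with inner radius at most $2a_i$, is nonflat and has group $\Gamma$ at infinity.*

*Proof.* Lemma 3.1 gives $a_i>0$, and the convergence gives $a_i=o(b_i)$. By Lemma 3.2, the limits at all scales $s_i$ with $a_i\ll s_i\le b_i$ are the cone. If the limit at scale $a_i$ were flat too, (G) would give $o(1)$-necks with radii $(a_i/2,b_i)$. ∎

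### 3.2 Completions of a Core

Consider a neck containing $A(\rho/8,\rho)$, and let $\theta\rho^2\le\epsilon_1$. A *$\theta$-completion at radius $\rho$* is a metric $\tilde g$ on $X_\rho\cup A(\rho,\infty)/\Gamma$ that equals $g$ on $X_\rho$ and satisfies
$$|\tilde g-g_E|_k\le\epsilon_1\quad(r\ge\rho/8),\qquad|Ric(\tilde g)|_{k-2}\le\theta(\rho/r)^{\beta+2}\quad(r\ge\rho/4).$$

**Lemma 3.4 (Independence of the Completion).** *A completion has a harmonic chart at infinity with $|\tilde g-g_E|_k\le C\epsilon_1(\rho/r)^\beta$. Two $\theta$-completions of the same $(X_\rho,g)$ satisfy*
$$|\mathcal E(\tilde g_1)-\mathcal E(\tilde g_2)|\le C\theta^2\rho^{m+2}.$$

*Proof.* Let $\rho=1$. Cut both metrics off to $g_E$ inside $A(1/8,1/4)$ in the same way. This gives metrics $\bar g_1,\bar g_2$ on $\mathbb R^m$ that agree on $B_1$, and it does not change the difference of the functionals.

By Lemma 3.2, (G) and (L), each $\bar g_j$ has global harmonic coordinates $u_j$ in which it tends to $g_E$. Put $G_j=(u_j)_*\bar g_j$. In these coordinates $Ric=-\frac12\Delta G_j+$ quadratic terms, so (L) gives $|G_j-g_E|_k\le C\epsilon_1(1+r)^{-\beta}$.

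Let $\nu=\sup(1+r)^\beta|G_1-G_2|_2$. The map $\phi=u_2u_1^{-1}$ fixes $0$ and is an isometry from $G_1$ to $G_2$ on $B_{0.9}$. Rotate $u_2$ so that $d\phi(0)$ is symmetric and positive; we use $\nu$ for the rotated charts. Then $d\phi(0)=I+O(\nu)$. The transformation law of the Christoffel symbols gives $\|\phi-\mathrm{id}\|_{C^{3,1/2}(B_{0.8})}\le C\nu$.

Consequently $Ric(G_1)-Ric(G_2)$ has weighted norm at most $C\theta+C\epsilon_1\nu$. By (L), $\nu\le C\theta+C\epsilon_1\nu$, so $\nu\le C\theta$.

Extend $\phi|_{B_{0.6}}$ to a diffeomorphism that is the identity outside $B_{0.8}$. Then $\phi^*G_2-G_1$ is $O(\theta r^{-\beta})$, and it is supported where $Ric(G_1)=O(\theta r^{-\beta-2})$. Integrate (2.2) along the segment between the two metrics. ∎

### 3.3 An Inequality on Bubble Trees

**Proposition 3.5 (Bubble Tree Inequality).** *Let $\tilde g_i$ be $\theta_i$-completions at radius $1$ of slices of a refined sequence, with $\theta_i\to0$. Then*
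$$|\mathcal E(\tilde g_i)|\le o(1)\big(\|Ric\|_{L^2(X_1)}+\theta_i\big).$$

*Proof.* It suffices to prove this along a subsequence of any given subsequence. Constants may depend on the limit.

*Step 1. The tree.* The completions subconverge to a Ricci-flat ALE orbifold, which we call the root. At each singular point apply Lemma 3.3 with $b_i\to0$ slowly, and repeat on the new limit. The orders of the groups decrease, so we obtain a finite rooted tree of Ricci-flat ALE orbifolds $(Y_v,g_v)$.

By (G) and Lemma 3.2, each edge $e$ corresponds to a harmonic chart on $A(e^{-2L_e},1)/\Gamma_e$, in the unit of length of the parent. Here $L_e=L_e^i\to\infty$ and
$$|g-g_E|_k\le C\big(r^{1/2}+(e^{-2L_e}/r)^{1/2}\big).$$
These charts converge to harmonic charts at the punctures and ends of the $Y_v$. Removing the charted regions, except the end of the root, leaves pieces $\Omega_v$. We may enlarge the $\Omega_v$ by fixed collars whenever convenient.

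For any large $L=(L_e)$, let $Y_L$ be obtained by joining the $\Omega_v$ with such annuli. The unit of length $\ell_v$ on $\Omega_v$ is the product of the $e^{-2L_e}$ over the edges between $v$ and the root. Formulas on $\Omega_v$ are written in this unit. On $Y_L$ define:

- the metric $g_L$, obtained by patching the $g_v$ at the middles of the annuli;
- a length function $\varrho$, equal to the radius on the annuli and the root end, and comparable to $\ell_v$ on the rest of $\Omega_v$;
- a weight $\eta$, equal to $r^{1/4}+(e^{-2L_e}/r)^{1/4}$ on the annuli, to $r^{-\beta}$ on the root end, and to $1$ elsewhere.

Scale invariant norms on $Y_L$ are taken at scale $\varrho$. Decrease $\beta$ slightly. The charts and the convergence maps then identify $\tilde g_i$ with a metric on $Y_{L^i}$ such that $\sup|\tilde g_i-g_{L^i}|_3/\eta\to0$.

*Step 2. The gauge.* Let $\bar\nabla$ be the coordinate connection on the annuli and the root end. Let it be the Levi-Civita connection of $g_v$ in the interior of $\Omega_v$, with a convex combination on collars. Put $W(g)=\operatorname{tr}_g(\nabla^g-\bar\nabla)$. Since the charts are harmonic, $W(g_v)=0$.

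For a vector field $w$, the equation $W(\phi_*g)=w$ says that the tension field of $\phi:(Y_L,g)\to(Y_L,\bar\nabla)$ equals $-w\circ\phi$. Write $\phi=\overline{\exp}\,Z$. On $Y_v$ the linearization in $Z$ is elliptic and asymptotic to $\Delta$ at all ends. It is Fredholm on fields of size $\varrho\eta$, because the exponents $5/4$, $3/4$ and $1-\beta$ are not integers. Choose compactly supported fields $V_j$ spanning a complement of its range, and let $w=\sum w_jV_j$.

To invert on $Y_L$, split a source at the middles of the annuli and solve on each $Y_v$. Cut each solution off three quarters of the way along the adjacent annuli. The error has weighted norm $o(1)$, so there is a uniformly bounded right inverse.

The contraction mapping principle now gives diffeomorphisms after which
$$W(\tilde g_i)=w^i\to0,\qquad\sup|\tilde g_i-g_{L^i}|_2/\eta\to0 .$$
Put $\Phi(g,w)=Ric(g)-\frac12\mathcal L_{W(g)-w}\,g$. Then $\Phi(\tilde g_i,w^i)=Ric(\tilde g_i)$.

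*Step 3. An estimate in $L^2$.* The linearization $P_v$ of $\Phi(\cdot,0)$ at $g_v$ is $-\frac12\Delta$ plus lower order terms. The scale invariant size of those terms tends to zero at all ends. By Hardy's inequality, for compactly supported $u$,
$$\langle P_vu,u\rangle\ge c\int(|\nabla u|^2+\varrho^{-2}|u|^2)-C\int_{\mathcal K}|u|^2,$$
where $\mathcal K$ is a fixed compact subset of the regular part.

By Rellich's theorem there are finitely many compactly supported tensors $\psi_j$ such that $P_v+\Pi_v$ is coercive, where $\Pi_vu=\sum\langle u,\psi_j\rangle\psi_j$. Let $\Pi=\sum_v\Pi_v$. Use a partition of unity whose gradient on the annulus $e$ is $O(1/(L_e\varrho))$. It shows that $D\Phi(g_L,0)+\Pi$ is uniformly coercive on $Y_L$.

Put
$$\|u\|=\|\varrho^{-1}u\|_{L^2}+\|\nabla u\|_{L^2}+\|\varrho\nabla^2u\|_{L^2},\qquad\mathsf M(g)=\|\varrho\,Ric(g)\|_{L^2}.$$
Call $g$ *close* if $|g-g_L|_2$ is uniformly small and is $O(r^{-\beta})$ on the root end. Let $g,g'$ be close and let $w$ be small. Coercivity and interior $H^2$ estimates give
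$$\|g-g'\|\le C\big\|\varrho\big(\Phi(g,w)-\Phi(g',w)+\Pi(g-g')\big)\big\|_{L^2},\tag{3.1}$$
since the nonlinear terms contribute only a small multiple of $\|g-g'\|$. Also $\mathsf M(g')\le\mathsf M(g)+C\|g-g'\|$. By (2.2),
$$|\mathcal E(g)-\mathcal E(g')|\le C\big(\mathsf M(g)+\|g-g'\|\big)\|g-g'\|.\tag{3.2}$$

*Step 4. A finite dimensional family.* For small $z=(\xi,w)$ and large $L$ we construct a close solution $g_{z,L}$ of
$$\Phi(g,w)+\Pi(g-g_L)=\sum\xi_j\psi_j\tag{3.3}$$
such that $F(z,L)=\mathcal E(g_{z,L})$ has property (D).

On an annulus, (3.3) is the equation of Appendix A, which is invariant under linear changes of coordinates. We use these to normalize the constant part of the solution. Let $B_e$ be small $\Gamma_e$-invariant symmetric matrices, and put $\phi_B(x)=x+\chi B_ex$. Here $\chi=1$ on the annulus. It is cut off in collars of the adjacent $\Omega_v$ on which $\bar\nabla$ is the coordinate connection and $V_j=\psi_j=0$.

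We solve for $g'=\phi_B^*g$. This only replaces $\bar\nabla$ on those collars by $\phi_B^*\bar\nabla$, which is holomorphic in $B$. The unknowns are

- $h_v=g'-g_v\in H^s(\Omega_v)$, with decay weight $\beta$ on the root end,
- the matrices $B_e$, and
- the data $(\mathsf a_e,\mathsf b_e)$ of Lemma A.1.

The equations are (3.3) on each $\Omega_v$, together with equality of the Cauchy data of $g'-g_E$ on the boundary of each annulus and $\mathcal C_{L_e}(\mathsf a_e,\mathsf b_e)$. After enlarging the $\Omega_v$, the data of the $g_v$ lie in the ball of Lemma A.1. Then the $g_v$ solve the system for $L=\infty$ and $z=0$.

Undoing $\phi_B$, the linearization at this solution is the problem $(P_v+\Pi_v)u_v=f_v$ on all the $Y_v$, with the following conditions. At each puncture $u_v$ tends to a constant matrix. The solution on the child tends to the same matrix at infinity, and the solution on the root tends to zero. Prescribed jumps of the Cauchy data are converted into sources by extending them into $\Omega_v$.

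This problem is uniquely solvable, starting from the root. Subtract the prescribed behavior at infinity and apply Lax–Milgram. The Laplacian has no homogeneous solutions with degree in $(2-m,0)$ or $(0,1)$. So the finite energy solution is $O(r^{-\beta})$ at infinity and equals a constant plus $O(r^{1/4})$ at each puncture. For the same reason, every solution with the required limits has finite energy after the subtraction.

By Lemma A.1(b), the contraction mapping principle solves the system for all $L\in Q^n$, and also for the deformed maps of Lemma A.1(c). The solution is bounded and holomorphic in all parameters. For real parameters it gives $g_{z,L}$.

On the annuli $R=\operatorname{div}W$, so their contributions to $\mathcal E$ are boundary integrals. Hence
$$F=\sum_v\ell_v^{m-2}F_v(h_v)$$
with each $F_v$ bounded and holomorphic. The factors $\ell_v^{m-2}$ are bounded and $2\pi i$-periodic in each $L_e$.

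By Lemma A.1(c), $\mathcal D_e^NF$ is therefore the mixed difference, over the corners of $[0,1]^N$, of a bounded holomorphic function on the polydisc $|\zeta_j|<e^{c\operatorname{Re}L_e}$. Cauchy's estimate gives (D) when $\operatorname{Re}L_e\ge4N$. In the remaining range (D) follows from boundedness.

*Step 5. Conclusion.* Compare $g_{z,L}$ with $g_{z',L'}$ for nearby real parameters. Identify $Y_{L'}$ with $Y_L$ by stretching a collar at the inner end of each annulus.

Changing $z$ changes (3.3) by $O(|z-z'|\varrho^{-2})$ on a bounded set. Changing $L_e$ changes it by $O(|L_e-L_e'|\varrho^{-2})$ on that collar and the region it encloses, where $\int\varrho^{-2}\le Ce^{-2(m-2)L_e}$. By (3.1) and (3.2),
$$|\partial_zF|+\sum_ee^{L_e}|\partial_{L_e}F|\le C\,\mathsf M(g_{z,L}).\tag{3.4}$$

Put $\xi^i_j=\langle\tilde g_i-g_{L^i},\psi_j\rangle$ and $\mathsf M_i=\mathsf M(\tilde g_i)$. Then $z^i=(\xi^i,w^i)\to0$. Since $2\beta+2>m$,
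$$\mathsf M_i\le C\big(\|Ric\|_{L^2(X_1)}+\theta_i\big).$$
Also $\mathsf M_i\to0$, by (2.1) and the comparability of $\varrho$ and $r_{Rm}$ on $X_1$.

The metric $\tilde g_i$ solves (3.3) up to the error $Ric(\tilde g_i)$. So (3.1) and (3.2) give
$$\mathsf M(g_{z^i,L^i})\le C\mathsf M_i,\qquad|\mathcal E(\tilde g_i)-F(z^i,L^i)|\le C\mathsf M_i^2 .$$
Apply (2.2) to the scaling variation $2g-\mathcal L_{\chi x}g$, where $\chi$ cuts off to the root end. This gives $|\mathcal E(\tilde g_i)|\le C\mathsf M_i$, so $F(z^i,L^i)\to0$. By Corollary 2.4 and (3.4), $|F(z^i,L^i)|\le o(1)\mathsf M_i$. The proposition follows. ∎

### 3.4 Persistent Necks

In this subsection the refined sequence is defined on $(-2,2)$. We are given embeddings $\Psi_i$ such that

- **(P1)** $\Psi_i$ is an $\epsilon_0$-neck with radii $(\lambda_i,1)$ for every $|t|\le1$, and $\lambda_i\to0$;
- **(P2)** $\int_{-1}^1\sup|\Psi_i^*Ric|_k\,dt\le\epsilon_0$;
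- **(P3)** $Rm\to0$ uniformly on $A(1/4,1)\times[-1,1]$.

The constant $\epsilon_0\ll\epsilon_1$ is fixed in the proof of Proposition 3.8. Choose $K=K_i\to0$ that dominates $\sqrt{\sigma_i}$, $\lambda_i^{1/2}$ and the curvature in (P3). By (2.1) and Lemmas 3.1 and 3.2, on the neck
$$|Ric|_k\le CK/r,\qquad r^{2+j}|\nabla^jRm|\le C\epsilon_0\big((\lambda/r)^{1/2}+r^{1/2}\big)\quad(j\le k-2).\tag{3.5}$$

Let $\rho$ be a fixed multiple of $\lambda$, with $\rho\ge10^3\lambda$. Constants $C$ do not depend on this multiple or on $\epsilon_0$. Put
$$\eta=(\rho/r)^{1/2}+r^{1/2},\qquad d(t)=\sup_{A(\rho/32,\rho/16)}|Ric|_1 .$$

**Lemma 3.6 (Splitting of the Ricci Tensor).** *Let $\frac32\le\alpha<m-2$, and let $\epsilon_0$ be small depending on $\alpha$. There is $\nu\in(0,m)$ with the following property. Put*
$$\theta(t)=K+\int_{-1}^1\rho^\nu(\rho^2+|t-t'|)^{-1-\nu/2}d(t')\,dt'.$$
*For $|t|\le3/4$ and $\rho/8\le r\le1/2$ we have $Ric=S+S'$, where*
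$$|S|_k\le CK,\qquad r|\nabla S|_{k-3}\le CK\eta,\qquad|S'|_k\le C\theta(\rho/r)^\alpha.$$

*Proof.* Let $\chi$ vanish for $r\le\rho/32$ and equal $1$ for $r\ge\rho/16$. Let $S'$ solve $(\partial_t-\Delta_L)S'=(\partial_t-\Delta_L)(\chi Ric)$ on the neck, with zero initial and boundary values. The source is at most $C\rho^{-2}d$ and is supported in $A(\rho/32,\rho/16)$. Put $S=\chi Ric-S'$. Away from the source, both norms are subsolutions of $\partial_t-\Delta-C|Rm|$.

For small $\gamma>0$ put
$$p=\frac{2m-4\gamma}{4+\gamma},\qquad\alpha'=2p-2+\gamma,\qquad H(r,\tau)=\rho^{\alpha'}r^{-\gamma}\tau^{-p}e^{-r^2/((4+\gamma)\tau)}.$$
As $\gamma\to0$ we have $\alpha'\to m-2$. Fix $\gamma$ so that $\nu=\alpha'-\alpha>0$. For the Euclidean Laplacian,
$$(\partial_\tau-\Delta)H=\Big(\frac{\gamma(m-2-\gamma)}{r^2}+\frac{\gamma r^2}{(4+\gamma)^2\tau^2}\Big)H .$$
The right side absorbs the potential and the $O(\epsilon_0)$ errors in the metric. Also $H(r,\rho^2)\ge\rho^{-2}/C$ on the support of the source. The maximum principle gives
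$$|S'|\le C\int_{-1}^tH(r,t-t'+\rho^2)\,d(t')\,dt'\le C(\rho/r)^\alpha\int_{-1}^1\rho^\nu(r^2+|t-t'|)^{-1-\nu/2}d(t')\,dt'.$$
The last integral varies by a bounded factor over times of order $r^2$. Interior estimates then give the bound on $S'$.

The initial and boundary values of $S$ are at most $CK/r$. For a small fixed $\mu$ and $\epsilon_0\ll\mu$, (3.5) shows that
$$CK\big(1+\mu(\lambda/r)^{1/2}-\mu r^{1/2}\big)(r^2+1+t)^{-1/2}$$
is a supersolution. The first factor absorbs the potential. The second satisfies $(\partial_t-\Delta)(r^2+1+t)^{-1/2}\ge\frac12(r^2+1+t)^{-3/2}$ in the Euclidean metric, and so absorbs the cross term. Thus $|S|\le CK$ for $t\ge-7/8$, and $|S|_k\le CK$ for $t\ge-13/16$.

Finally,
$$(\partial_t-\Delta)|\nabla S|\le C\epsilon_0r^{-2}|\nabla S|+CK\eta r^{-3}.$$
Put $\tau=t+13/16$. On $\{r\ge\rho/16,\ r^2\le\tau/C\}$, compare $|\nabla S|$ with the supersolution $CK(\rho^{1/2}r^{-3/2}+r^{-1/2}\tau^{-1/4})$. On the boundary of that set it dominates the known bound $CK/r$. Interior estimates finish the proof. ∎

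By (3.5), $\theta\rho\le CK$. Also $\theta$ varies by a bounded factor over times of order $\rho^2$.

**Lemma 3.7 (Existence of Completions).** *Take $\alpha=3/2$. For $|t|\le3/4$, the metric $g(t)$ has a $C\theta(t)$-completion at radius $\rho$. It is $C\epsilon_0$-close to $g_E$ for $r\ge\rho/8$, and it agrees with $g(t)$ on $X_{3\rho/2}$.*

*Proof.* Use the chart of Lemma 3.2 at time $t$, and write $h=g-g_E$. Then $|h|_k\le C\epsilon_0\eta$, and $|h|_k\le CK$ where $r$ is comparable to $1$. Put $\omega=Kr^2+\theta\rho r$. Let $S_0$ be the mean of the components of $S$ on $r=\sqrt\rho$. Lemma 3.6 gives
$$|S_0|\le CK,\qquad|Ric-S_0|_{k-2}\le C\eta\,\omega/r^2 .$$
Fix a radial cutoff $\chi$ that equals $1$ near $0$ and vanishes before the outer boundary of the chart. Put $\hat g=g_E+\chi h$.

Define a weight $\mathsf w$ by $\mathsf w=\eta\omega/r^2$ on $[\rho,1]$, by $\mathsf w=\mathsf w(\rho)$ for $r\le\rho$, and by $\mathsf w=Kr^{-\beta-2}$ for $r>1$. Derivatives are scaled by $\max(r,\rho)$. Consider invariant sources $f=\chi S_1+f'$ on $\mathbb R^m$, where $S_1$ is constant, with norm
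$$\|f\|=|S_1|/K+\sup|f'|_{k-2}/\mathsf w .$$

Let $u_0$ be the decaying solution of $-\frac12\Delta u_0=f$. Its first order Taylor polynomial at $0$ equals $\mathcal L_Zg_E$ for a unique quadratic field $Z$ with $Z(0)=0$ and $dZ(0)$ symmetric. Put
$$u=u_0-\mathcal L_{\chi Z}g_E,\qquad W=\operatorname{div}u_0-\tfrac12\nabla\operatorname{tr}u_0 .$$
Lie derivatives lie in the kernel of $DRic_{g_E}$, so
$$DRic_{g_E}(u)-\tfrac12\mathcal L_Wg_E=f .$$

The constant part of $f$ contributes $O(\|f\|Kr^2)$ to the Taylor remainder of $u_0$. By the Newtonian kernel, $f'$ contributes at most
$$C\|f\|\Big(r^2\int_r^\infty\mathsf w\,\frac{ds}s+r\int_0^r\mathsf w\,ds\Big)\le C\|f\|\omega\qquad(\rho\le r\le1).$$
Invariance gives $W(0)=0$. By Schauder estimates, $|u|_k+r|W|_{k-1}$ is at most $C\|f\|\omega$ on $[\rho,1]$, and at most $C\|f\|Kr^{-\beta}$ for $r\ge1$.

Since $\omega\le CK\eta$ on $[\rho,1]$, it follows that for $r\ge\rho$
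$$Ric(\hat g+u)-\tfrac12\mathcal L_W(\hat g+u)=Ric(\hat g)+f+\mathcal R(f),\qquad|\mathcal R(f)|_{k-2}\le C(\epsilon_0+K\|f\|)\|f\|\,\mathsf w .$$
The corresponding Lipschitz bound holds too. Let $\chi_\rho$ vanish for $r\le\rho$ and equal $1$ for $r\ge2\rho$. The equation $f=-\chi_\rho(Ric(\hat g)+\mathcal R(f))$ has a solution with $\|f\|\le C$, by contraction.

For $r\ge2\rho$, the metric $\hat g+u$ then satisfies $Ric=\frac12\mathcal L_W(\hat g+u)$. The Bianchi identity gives $\Delta W+Ric(W)=0$ there. The field $W$ decays, and $|W|_{k-1}\le C\theta\rho$ where $r$ is comparable to $\rho$. Cut $W$ off near $r=2\rho$ and apply (L) for invariant vector fields. This gives
$$|W|_{k-1}\le C\theta\rho(\rho/r)^{\beta+1},\qquad\text{hence}\qquad|Ric(\hat g+u)|_{k-2}\le C\theta(\rho/r)^{\beta+2}.$$
Cut $u$ off in $A(2\rho,4\rho)$, where it is $O(\theta\rho^2)$. Then glue the chart to the original one by (G). ∎

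**Proposition 3.8 (The Core Hardly Moves).** *If $\epsilon_0$ is small and (P1)–(P3) hold, then for every $j$ and every $c>0$,*
$$\int_{-1/2}^{1/2}\sup\big\{r_{Rm}^j|\nabla^jRic|:x\in X_1,\ r_{Rm}\ge c\lambda_i\big\}\,dt\to0 .$$

*Proof.* Put $D(t)^2=\int_{X_\rho}|Ric|^2$ and $P(s,\rho)=\int_{-s}^sD^2\,dt$. Let $\frac58\le s<s'\le\frac34$. We write $\mathrm{Err}$ for terms of the form $o(\lambda^m)(s'-s)^{-m-3}$, where the $o(\cdot)$ is uniform in $s$ and $s'$. The energy bound and Hölder's inequality give $P\le C\rho^{m-4}$. So $P\le\mathrm{Err}$ when $s'-s\le C\rho^2$, and below we may assume the opposite.

*Step 1. The error function.* Apply Young's inequality to the convolution defining $\theta$. The part with $|t-t'|\ge(s'-s)/2$ is controlled by (P2). Interior estimates bound $d$ by spacetime $L^2$ norms of $Ric$. For each $\alpha$ this gives
$$\rho^m\int_{-s}^s\theta^2\,dt\le C\big(P(s',\rho)-P(s',\rho/64)\big)+\mathrm{Err}.\tag{3.6}$$

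*Step 2. Almost monotonicity.* Take $\alpha=3/2$, and let $\mathcal E(t)$ be the functional of the completion $\tilde g(t)$ of Lemma 3.7. For $t\le t'\le t+\rho^2$ consider
$$\tilde g(t)+\chi\,(g(t')-g(t)),$$
where $\chi=1$ on $X_\rho$ and $\chi=0$ outside $X_{3\rho/2}$. This is a $C\theta(t)$-completion of $g(t')$.

By (2.2), the derivative of its functional in $t'$ is $\int_{X_\rho}(2|Ric|^2-R^2)+O(\theta^2\rho^m)$. Together with Lemma 3.4,
$$\mathcal E(t+\rho^2)-\mathcal E(t)\ge2\int_t^{t+\rho^2}D^2-C\theta(t)^2\rho^{m+2}.\tag{3.7}$$
Apply Proposition 3.5 after rescaling, along arbitrary sequences of times. Uniformly in $t$,
$$|\mathcal E(t)|\le o(1)\,\rho^{m/2}\big(D(t)+\theta(t)\rho^{m/2}\big).\tag{3.8}$$

*Step 3. Hole filling.* Choose a grid $t_j$ in $[-s',s']$ of spacing $\rho^2$ with $\rho^2\sum D(t_j)^2\le P(s',\rho)$. This is possible by averaging over its position. Multiply (3.7) at $t_j$ by weights in $[0,1]$. Let the weights equal $1$ on the steps meeting $[-s,s]$, vanish near $\pm s'$, and have increments at most $C\rho^2/(s'-s)$.

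Sum by parts, and use (3.8) and Cauchy–Schwarz:
$$P(s,\rho)\le o(1)P(s',\rho)+C\rho^m\int_{-s'}^{s'}\theta^2\,dt+\mathrm{Err}.$$
Combine this with (3.6), using an intermediate value of $s$:
$$P(s,\rho)\le C\big(P(s',\rho)-P(s',\rho/64)\big)+o(1)P(s',\rho)+\mathrm{Err}.$$
Widman's hole filling device, namely adding $CP(s',\rho/64)$ to both sides, gives
$$P(s,\rho/64)\le\vartheta P(s',\rho)+\mathrm{Err}.\tag{3.9}$$
Here $\vartheta<1$ is independent of $\rho/\lambda$ and of $\epsilon_0$.

*Step 4. Conclusion.* Choose $\delta\in(0,\frac12)$ with $\vartheta\,64^{2\delta}<1$. Now fix $\epsilon_0$ so that Lemma 3.6 also holds for $\alpha=m-2-\delta$, and apply it at $\rho_0=10^3\lambda$. Since $m-2\alpha\le2\delta$, the lemma and (3.6) give
$$P(s,64^n\rho_0)\le C_\delta64^{2\delta n}P(s',\rho_0)+\mathrm{Err}$$
for each fixed $n$. Apply (3.9) $n$ times, with $n$ large. We obtain
$$P(s,\rho_0)\le\tfrac12P(s',\rho_0)+\mathrm{Err}.$$

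Iterate this along a sequence $s_j\nearrow\frac34$ whose gaps decrease geometrically with ratio close to $1$. The result is $P(\frac{11}{16},\rho_0)=o(\lambda^m)$. By (3.6), $\int_{-5/8}^{5/8}\theta^2\to0$.

The assertion now follows from Lemma 3.6 and interior estimates on $A(\rho_0/4,1/4)$. On $X_{\rho_0/4}$ it follows from the $L^2$ bound and interior estimates. For $r\ge1/4$ it follows from (2.1). ∎

### 3.5 Every Neck is Persistent

**Theorem 3.9 (Persistence of Necks).** *Consider a refined sequence on an interval $J\ni0$. At time $0$, let $\Psi_i$ be $\frac{\epsilon_0}2$-necks with radii $(\lambda_i,1)$ such that $Rm\to0$ on $A(1/4,1)$. Then for every compact interval $I\subset J$,*
$$\int_I\sup|\Psi_i^*Ric|_k\,dt\to0 .$$

*Proof.* We may assume that $0\in I$. We may also assume that $\lambda_i\to0$, since otherwise Lemma 3.1 and (2.1) suffice. Fix $\tau_0>0$ much smaller than the distance from $I$ to $\partial J$.

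Call an $\frac{\epsilon_0}2$-neck with radii $(a,b)$ at time $t$ *good*. Its *lifetime* is the largest $\tau\le\min(b^2,\tau_0)$ such that $\int_{t-\tau}^{t+\tau}\sup|Ric|_k\le\epsilon_0/4$. It remains an $\epsilon_0$-neck on $[t-\tau,t+\tau]$. By Lemma 3.1 and (2.1),
$$\tau\ge\min(b^2,\tau_0,a).$$
By Lemma 3.2 there is $\Lambda\ge2$ such that every sufficiently long $\epsilon_0$-neck with radii $(a,b)$ contains a good neck with radii $(\Lambda a,b/\Lambda)$. We call this its *improvement*.

**Claim.** *Suppose that an embedding is an $\epsilon_0$-neck with inner radius $a_i\ll\sqrt{\tau_i}$ throughout an interval $I_i$ of length at most $C\tau_i$. Suppose also that, at all times of $I_i$, its improvement has lifetime at least $\tau_i$ and $\tau_i|Rm|\to0$ at radii comparable to $\sqrt{\tau_i}$. Then $\int_{I_i}\sup|Ric|_k\to0$ on this neck.*

To see this, rescale by $\tau_i$ about any time of $I_i$, and truncate the improvement at radius $1$. It satisfies (P1) and (P2), and (P3) follows from (2.1). Proposition 3.8 controls the part $r\le\sqrt{\tau_i}/2$ of the original neck for a time $\tau_i$. The rest is controlled by (2.1). A bounded number of such time intervals covers $I_i$, which proves the Claim.

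Next we show that good necks at times in $I$, with outer radius bounded below, have lifetimes bounded below. Otherwise there are such necks with $\tau\to0$. If an improvement at some time in $[t-\tau,t+\tau]$ has lifetime less than $\tau/\Lambda^2$, pass to it and repeat.

During this process $\tau/b^2$ does not increase, $a$ increases, and $\tau\ge a$. So it stops after finitely many steps, at a time still close to $I$. The last neck has $a\ll\sqrt\tau\ll b$, and the integral over its lifetime is exactly $\epsilon_0/4$. Lemma 3.2 gives $\tau|Rm|\to0$ at radii comparable to $\sqrt\tau$. This contradicts the Claim.

Finally, let $I_i$ be the largest subinterval of $I$ containing $0$ on which $\Psi_i$ is an $\epsilon_0$-neck. On $I_i$ the curvature on $A(1/4,1)$ stays $o(1)$, by (2.1). By Lemma 3.2 it then tends to zero at every fixed radius. The Claim applies with a constant $\tau_i$, so the integral over $I_i$ tends to zero. Hence $I_i=I$ for large $i$. ∎

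## 4 Space of Ricci Flows

### 4.1 Smooth Compactness

**Lemma 4.1 (Removable Singularities).** *Let $g(t)$ be a $\Gamma$-invariant Ricci flow on a punctured ball, for $t$ in an open interval. Suppose that $|g-g_E|_k\le\epsilon_0$ and $|Ric|_{k-2}\le C/r$. Then in suitable equivariant coordinates it extends to a smooth Ricci flow across the origin.*

*Proof.* We may assume that $\epsilon_0$ was fixed small enough for the barrier below. By Lemma 3.2, $|Rm|\le Cr^{-3/2}$ near the origin.

Suppose that $0\le u\le Cr^{-3/2}$ and $(\partial_t-\Delta)u\le Cr^{-3/2}u+C$ for $t\ge t_1$. On a small ball, for every $\nu>0$, the function
$$C_1(1-C_2r^{1/2})\big(r^2+\tfrac12(t-t_1)\big)^{-3/4}+\nu r^{-7/4}$$
is a supersolution that dominates $u$ on the parabolic boundary and near $r=0$. Here $C_1$ and $C_2$ are large, and we use $m\ge4$. Letting $\nu\to0$ shows that $u$ is bounded on compact later time intervals.

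This applies first to $u=|Rm|$. If $Rm,\dots,\nabla^jRm$ are bounded, interior estimates give $|\nabla^{j+1}Rm|\le C/r$. Its evolution equation then lets us take $u=|\nabla^{j+1}Rm|$. So all covariant derivatives of the curvature are bounded.

At a fixed time, use the harmonic chart of Lemma 3.2. There $g-g_E=O(r^{1/2})$ with scaled derivatives, so $g\in W^{1,p}$ for some $p>m$. The elliptic equation for $g$ holds weakly across the origin. The bounds on $\nabla^jRic$ give $g\in C^\infty$ by bootstrapping. Integrating $\partial_tg=-2Ric$ gives smoothness in the same chart at the other times. ∎

*Proof of Theorem 1.* Fix an interior time $t_0$, and pass to a subsequence that converges at $t_0$ by Theorem 2.2. Let $p$ be a singular point of the limit. Blowups at $p$ converge to the flat cone, smoothly away from the vertex. By (G), the slices $g_i(t_0)$ therefore contain $\frac{\epsilon_0}2$-necks about $p$ with radii $(\lambda_i,r_0)$. Here $r_0$ is fixed and $\lambda_i\to0$ slowly.

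We claim that for some $\delta>0$ and all large $i$, these remain $\epsilon_0$-necks for $|t-t_0|\le\delta$. Otherwise, for each $j$ we can choose $i_j$ arbitrarily large so that the claim fails for $\delta=c_1j^{-2}$, where $c_1$ is a small constant. On $r\ge1/j$ the metric changes by $o(1)$ during this time, by (2.1). On $r\le1/j$ it changes by $o(1)$, by Theorem 3.9 applied after multiplying lengths by $j$. This is a contradiction.

By Lemma 3.1, throughout this time interval the cores have diameter tending to zero, and $r_{Rm}\to0$ on them. By (2.1) and Lemma 4.1, the flows converge near $p$ to a smooth orbifold flow.

Away from small balls about the singular points, the limit at time $t_0$ has bounded curvature. This follows from energy concentration and the energy bound. So (2.1) gives smooth convergence there on a uniform time interval. We have proved the theorem on a neighborhood of $t_0$.

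Start at time $0$. A diagonal argument gives a subsequence whose open interval of convergence cannot be enlarged by passing to a further subsequence. If it had an interior endpoint $t_0$, the local statement at $t_0$ would enlarge it. Indeed, on the overlap the two limit flows are limits of the same pointed sequence, so they agree. ∎

### 4.2 The Scalar Curvature at a Singular Time

*Proof of Theorem 2.* The scalar curvature is bounded below. So if the conclusion fails, then $(T-t)\sup|R|\to0$. Let $t_i\to T$ and $\tau_i=T-t_i$. By Perelman's noncollapsing theorem [Pe], the flows
$$g_i(t)=\tau_i^{-1}g(t_i+\tau_it)$$
form a refined sequence on $(-\infty,1)$. By Theorem 1, applied on compact subintervals, they subconverge for any choice of base points to an orbifold flow. This flow is scalar-flat, hence Ricci-flat and static.

*Step 1. Every such limit is flat.* Near a regular point of the limit, apply pseudolocality at a time close to $1$. The curvature of $g_i$ stays bounded there up to time $1$. By Shi's estimates, the convergence to the static limit is then uniform up to time $1$.

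If the limit is nonflat, we obtain open sets $U_i$ on which $C^{-1}\le\tau_i|Rm|\le C$ for all $t\in[t_i,T)$, each carrying a definite amount of energy. Along a sparse subsequence these sets are disjoint. This contradicts the energy bound.

*Step 2. The scale of the bubble.* Since the flow does not extend, there is a point $x$ such that the curvature is unbounded in every neighborhood of $x$ as $t\to T$. By Step 1, every limit based at $x$ is a cone $\mathbb R^m/\Gamma$ with $x$ at the vertex.

Let $\lambda(t)$ be the infimum of the inner radii of $\frac{\epsilon_0}2$-necks at time $t$ that have outer radius $\sqrt{T-t}$ and meet $B_t(x,\sqrt{T-t})$. By Lemma 3.3,
$$0<q(t):=\lambda(t)/\sqrt{T-t}\to0 .$$
Choose $t_i\to T$ with $q(t)\le2q(t_i)$ for all $t\ge t_i$. Choose such necks $\Psi_i$ at time $t_i$, with inner radii $\lambda_i\le2\lambda(t_i)$.

By Lemma 3.3 the limit at scale $\lambda_i$ is nonflat. By analyticity its end is nonflat. So there are points $y_i$ in these necks at which $r$, $r_{Rm}$ and $|Rm|^{-1/2}$ are all comparable to $\lambda_i$.

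*Step 3. The contradiction.* By Theorem 3.9, the metric on $\Psi_i$ changes by $o(1)$ up to time $t_i+s\tau_i$, for each $s<1$. Let $s_i\to1$ slowly, and put $t_i'=t_i+s_i\tau_i$. At time $t_i'$, both $r_{Rm}(y_i)$ and $|Rm|^{-1/2}(y_i)$ are still comparable to $\lambda_i$. Moreover
$$\lambda_i+d_{t_i'}(x,y_i)=o\big(\sqrt{T-t_i'}\big).$$
On the other hand, the choice of $t_i$ gives
$$\lambda(t_i')\le2\sqrt{1-s_i}\,\lambda(t_i)=o(\lambda_i).$$

Take a neck at time $t_i'$ that nearly realizes $\lambda(t_i')$. Its core tends to the vertex at scale $\sqrt{T-t_i'}$, so $y_i$ lies in this neck or in its core. By Lemma 3.1, $y_i$ lies in the neck, at a radius comparable to $\lambda_i$. This radius is much larger than the inner radius and much smaller than the outer one. Lemma 3.2 gives $\lambda_i^2|Rm|(y_i,t_i')\to0$, a contradiction. ∎

## Appendix A. Necks of Complex Length

On $A(e^{-2L},1)$ consider $Ric(g)=\frac12\mathcal L_{W(g)}g$, where $W$ is defined by the coordinate connection. This equation has the form
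$$g^{ab}\partial_a\partial_bg_{ij}=Q_{ij}(g,\partial g),$$
with $Q$ quadratic in $\partial g$. Put $t=-\log r-L\in[-L,L]$ and $u=g-g_E$. Solving for $\partial_t^2u$, we get
$$\big(\partial_t^2-(m-2)\partial_t+\Delta_{S^{m-1}}\big)u=\mathcal N.$$
Here $\mathcal N$ is holomorphic, at least quadratic, and has coefficients independent of $t$. It is affine in the remaining second derivatives.

Let $\mathsf A$ and $\mathsf B$ act on spherical harmonics of degree $l$ by $l$ and $l+m-2$. Define $y=(p,q)$ by $u=p+q$ and $\partial_tu=-\mathsf Ap+\mathsf Bq$. Then
$$y'=\mathsf Hy+\mathcal G(y),\qquad\mathsf H=(-\mathsf A)\oplus\mathsf B,\qquad\mathcal G=(\mathsf A+\mathsf B)^{-1}(-\mathcal N,\mathcal N).$$

Fix an integer $s>m+5$. On the sphere, for small $y$,
$$\|\mathcal G(y)\|_{H^{s-1}}\le C\|y\|_{H^{s-1}}\|y\|_{H^s},$$
with the corresponding Lipschitz bound. The operator $\mathsf H$ is self-adjoint with *integer* spectrum. Its kernel is the degree zero part $p_0$ of $p$. We prescribe
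$$(p-p_0)(-L)=\mathsf a,\qquad q(L)=\mathsf b,\qquad p_0(0)=0 .$$

**Lemma A.1.** *There are $A,c>0$ and a ball of complex data $(\mathsf a,\mathsf b)$ in $H^{s-1/2}$ with the following properties.*

*(a) There is a map $\mathcal C_L(\mathsf a,\mathsf b)$, holomorphic in the data and in $L\in Q(A,1)$. For real $L$ it gives the end values $y(\pm L)$ of a solution whose size is at most $C$ times that of the data.*

*(b) $\mathcal C_L=\mathcal C_\infty+O(e^{-c\operatorname{Re}L})$. Here $\mathcal C_\infty$ gives the end values of the decaying solutions on the two half-cylinders, with data $\mathsf a$ and $\mathsf b$.*

*(c) If $N\le\operatorname{Re}L/4$, there are maps $\mathcal C_{L,\zeta}$, holomorphic in the data and in $\zeta\in\mathbb C^N$ for $|\zeta_j|<e^{c\operatorname{Re}L}$, which satisfy (b). For $\zeta\in\{0,1\}^N$ they equal $\mathcal C_{L+2\pi i\sum\zeta_j}$, whenever the latter is defined.*

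*Proof.* On a real interval $[-T,T]$ consider
$$y'=\omega(\tau)\big(\mathsf Hy+\mathcal G(y)\big).$$
Here $\omega\in L^\infty$ is even, $\omega=1$ for $|\tau|\ge T/2$, $\frac12<\operatorname{Re}\omega<2$, and $|\omega|<e^{cT}$. Measure $y$ by the norm of $e^{(T-|\tau|)/4}y$ in $L^2H^s\cap L^\infty H^{s-1/2}$. Measure sources in $L^2H^{s-1}$ with the same weight.

Integrate each eigenmode from the point where its value is prescribed. For an eigenvalue $\mu\ne0$ the kernel has modulus at most $e^{-|\mu||\tau-\tau'|/2}$. The zero mode is integrated outward from $0$, which the weight allows. By Young's inequality, the linear solution operator is uniformly bounded. It is holomorphic in $\omega$.

Where $\omega\ne1$, the size of $y$ is at most $e^{-T/8}$ times its norm. For $c$ small this absorbs any factor $Ce^{cT}$ in front of the quadratic term. So contraction gives a unique small solution, holomorphic in $\omega$ and in the data.

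For real $\omega$ the equation is a reparametrization of the original one, with $L=\int_0^T\omega$. By uniqueness, the end values then depend only on $L$. The set of allowed $\omega$ is convex, so by the identity theorem the same holds for complex $\omega$. Different choices of $T$ give the same function, since they agree for real $L$. Taking $T=\operatorname{Re}L$ and
$$\omega=1+\frac{4i\operatorname{Im}L}{T}\,\mathbf 1_{|\tau|\le T/4}$$
proves (a).

On the half-cylinders the same contraction works with decay exponent $1/2$. Cut these solutions off in $T/2\le|\tau|\le3T/4$. The result solves our problem up to an error of norm $O(e^{-T/16})$. This proves (b).

For (c), choose $N$ disjoint symmetric pairs $I_j$ of unit intervals in $T/4\le|\tau|\le T/2$. Adding $2\pi i$ to $\omega$ on $I_j$ adds $2\pi i$ to $L$. Make the substitution $y=e^{2\pi i\vartheta\mathsf H}\tilde y$, where $\vartheta(\tau)=\int_0^\tau\mathbf 1_{I_j}$. It is unitary in every Sobolev norm, and it is the identity outside $I_j$ because the spectrum is integral.

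The substitution restores the old linear part. On $I_j$ it replaces $\mathcal G$ by
$$\mathcal G^\sharp=(1+2\pi i)\,e^{-2\pi i\vartheta\mathsf H}\circ\mathcal G\circ e^{2\pi i\vartheta\mathsf H},$$
which obeys the same bounds. Define $\mathcal C_{L,\zeta}$ by using the nonlinearity $(1-\zeta_j)\mathcal G+\zeta_j\mathcal G^\sharp$ on each $I_j$. The estimates above apply without change for $|\zeta_j|<e^{cT}$. ∎

## Appendix B. Expansions from Difference Estimates

**Lemma B.1.** *A function with property (D) is admissible.*

*Proof.* First let $f$ be a bounded holomorphic function of one length, with values in a Banach space. Assume that $\|\mathcal D^Nf\|\le C_Ne^{-cN\operatorname{Re}L}$ for all $N$. Fix $N$ and a noninteger $b\in(0,cN)$, and put $n=\lceil b\rceil$.

Suppose that $\phi=O(e^{-b\operatorname{Re}L})$ far out in every horizontal half-strip. Consider the Cauchy–Heine integral
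$$\psi(L)=\frac1{2\pi i}\int_{A'}^\infty\phi(\xi)\,\frac{e^{n(\xi-L)}}{1-e^{\xi-L}}\,d\xi,\qquad0<\operatorname{Im}L<2\pi .$$
Moving the contour continues $\psi$ and shows that $\mathcal D\psi=\phi$. Since $n-1<b<n$, the function $\psi$ has the same decay as $\phi$. After $N$ such steps we have $\psi=O(e^{-b\operatorname{Re}L})$ with $\mathcal D^N(f-\psi)=0$.

Hence $f-\psi=\sum_{j<N}L^j\pi_j(L)$, where the $\pi_j$ are $2\pi i$-periodic and of polynomial growth. They are therefore convergent power series in $e^{-L}$. On half-strips this gives
$$f=\sum_{p<b}e^{-pL}P_p(L)+\mathsf r,\qquad\mathsf r=O(e^{-b\operatorname{Re}L}),$$
where $p$ runs over nonnegative integers and the $P_p$ are polynomials of degree less than $N$. Since $f$ is bounded, $P_0$ is constant.

We have $\mathcal D^N\mathsf r=\mathcal D^Nf$. Newton's difference formula then extends the bound on $\mathsf r$ to the far part of $Q$, at the cost of a factor $C(1+|\operatorname{Im}L|)^N$. That factor is polynomial in $\operatorname{Re}L$. As $b$ is arbitrary, $f$ has an expansion as in (ii), and its coefficients are unique.

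Now let $F$ have property (D). Taking the geometric mean of two estimates gives, for $e\ne e'$,
$$|\mathcal D_e^N\mathcal D_{e'}^MF|\le Ce^{-c(N\operatorname{Re}L_e+M\operatorname{Re}L_{e'})/2}.$$
Fix $M$, and apply the one variable result in $L_e$. Take as Banach space the holomorphic functions $u$ of the other variables, on their original domain, with norm
$$\sup|u|+\sum_{e'\ne e}\sup e^{cM\operatorname{Re}L_{e'}/2}|\mathcal D_{e'}^Mu| .$$
The remainders are then uniform in the other variables. Since $M$ is arbitrary, every coefficient has property (D) on the same domain, with $c/2$ in place of $c$. Induction on the number of lengths gives (i)–(iii), and successive expansion gives (iv). ∎
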